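\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\sC}{\mathsf C}
\newcommand{\sd}{\mathsf d}
\newcommand{\fp}{\mathsf p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Continuum limit and phases of scalar QED in d=3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We renormalize three dimensional lattice scalar QED with a massless gauge field, for all values of the couplings and with no bounded field approximation. We prove an extensive stability bound and convergence of the correlation functions on a torus. We then show that for every charge and quartic coupling the continuum theory has two phases. For large positive scalar mass squared the photon is massless. For large negative mass squared the field strength has a joint continuum and infinite volume limit, which is Euclidean invariant and reflection positive and has a mass gap.
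\end{abstract}

\section{Introduction}

\subsection{overview}

Scalar quantum electrodynamics couples a massless abelian gauge field to a scalar field with charge $e$, quartic coupling $\la$, and mass squared $\mu$. We put it on a three dimensional toroidal lattice with spacing $\ep$ and ask what survives as $\ep\to0$.

Dimock \cite{Dim15} showed that there are mass and energy counter terms for which the renormalization group flow of this model stays under control. His theorem assumes unit volume and small $e,\la$. It also makes a bounded field approximation, in which large fields are deleted at every step. He lists as unfinished the large field region, the stability bound, the convergence of correlation functions, the infinite volume limit, and mass generation. For arbitrary $e,\la>0$ and without any approximation we prove the following.
\begin{itemize}
\item For every real $\mu$ the logarithm of the partition function is bounded by a constant times the volume. On a fixed torus the partition function and all correlation functions converge as $\ep\to0$ (theorem \ref{main}).
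\item For $\mu$ large and positive the photon propagator at small momentum lies between $(1-\delta)/p^2$ and $1/p^2$, uniformly in the lattice spacing and the volume (theorem \ref{phases}).
\item For $\mu$ large and negative it is at most $C/(p^2+|\mu|)$. The field strength then converges as both cutoffs are removed, with no subsequences. The limit satisfies the Osterwalder--Schrader axioms, including rotation invariance, and has a mass gap (theorem \ref{phases}).
\end{itemize}

The closest earlier work is that of Balaban and King. Balaban \cite{Bal} proved ultraviolet stability with a massive gauge field. King \cite{King} built on this to construct continuum and infinite volume limits. According to the account in \cite{BCCKM}, he obtained the Osterwalder--Schrader axioms except for clustering and rotation invariance. Thus theorem \ref{main} is a counterpart of their results for the massless lattice model, with a different proof. The principal advance is theorem \ref{phases}. The two phases were studied at fixed lattice spacing in \cite{BBIJ}, \cite{KK}, \cite{BS}, and a multiscale approach to mass generation was begun in \cite{BIJ}. For $d=2$ see \cite{BFS}, \cite{BCCKM}, \cite{He}, and for fermions in $d=3$ see \cite{Dim20}.

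We make no large field expansion. Reflection positivity bounds the probability of a large field in a small block by a partition function on a small torus, and this allows an induction on the size of the torus. For bounded fields we use a truncation of Polchinski's equation \cite{Pol}, estimated as in \cite{KKS}, and a change of drift in the spirit of \cite{BG}.

Long distances are handled by a finite size criterion and a correlation inequality. The idea behind the criterion is that a defect in the partition function is squared when the torus is doubled. This idea is not new: see \cite{Lu} for spin chains, and \cite{OAI} for a related use of partition functions. The inequality compares a massless photon with a massive one. It combines an inequality from \cite{RSD} with a Gaussian mixture representation of the kind used in \cite{AHPS}. Rotation invariance comes from a commensurate tilted torus, an old device which we associate with \cite{King}.

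\subsection{the model}

Let $0<\ep\le1$ and $\La=\ep\bbZ^3/\Gamma$, with volume $|\La|$. The \emph{cubic} torus of side $L\in\ep\mathbb N$ has $\Gamma=L\bbZ^3$. The tori of \cite{Dim15} are cubic of side one. The \emph{tilted} torus of side $L=\sqrt5h$, $h\in\ep\mathbb N$, has periods
\[
(2h,h,0),\qquad(-h,2h,0),\qquad(0,0,h'),\qquad h'=\ep\lceil L/\ep\rceil .
\]
A torus of side $L$ means either of these. Integrals are sums with weight $\ep^3$, and $\|\cdot\|$ is the $L^2$ norm.

The fields are a complex scalar $\phi$ on sites and a real gauge field $A$ on bonds. On the bond $[x,y]$ we have $\pa_A\phi=\ep^{-1}(e^{ie\ep A(x,y)}\phi(y)-\phi(x))$. Gauge transformations are $(A,\phi)\to(A-d\theta,e^{ie\theta}\phi)$. The action is
\be
\begin{split}
S_{cl}&=\tfrac12\|dA\|^2+\tfrac12\ka^2\|A\|^2+\tfrac12\|\pa_A\phi\|^2+\tfrac12\mu\|\phi\|^2+\tfrac14\la\|\phi\|_4^4,\\
S&=S_{cl}+\tfrac12\mu_\ep\|\phi\|^2+\mathcal E_\ep|\La| ,
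\end{split}
\ee
where $\mu_\ep,\mathcal E_\ep$ are counter terms. Scalar QED is the case $\ka=0$. For comparison we also allow $\ka\ge1$. Put $M=\max(1,|\mu|^{1/2},\ka)$.

We use Landau gauge. Thus $A=A^\perp+a$, where $A^\perp$ has mean zero and $d^TA^\perp=0$. The constant $a$ lies in the Voronoi cell of $e^{-1}\Gamma^*$, where $\Gamma^*$ is the lattice of momenta, so $|a|\le2\pi/eL$. Write $\Phi=(A,\phi)$ and let $\phi_0$ be the mean of $\phi$.

Let $\bbE$ be integration with respect to the following reference measure. The nonzero modes have the Gaussian probability distribution with density proportional to $\exp(-\frac12\|\pa\Phi\|^2)$. The zero modes have the measure $\Theta(a)\,da\,d\phi_0$. Here $\Theta=1$ if $\ka=0$, and otherwise
\[
\Theta(a)=\sum_{a'\in e^{-1}\Gamma^*}\exp\big(-\tfrac12\ka^2|\La|(|a+a'|^2-|a|^2)\big),\qquad 1\le\Theta\le C(1+(\ka^2L)^{-3/2}).
\]
With $V=S-\frac12\|dA\|^2-\frac12\|\pa\phi\|^2$, the partition function and the expectation are
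\be
Z=\bbE\,e^{-V},\qquad \nu(O)=Z[O]/Z,\qquad Z[O]=\bbE\,Oe^{-V}.
\ee

Let $\om(p)$ be the symbol of $-\Delta$. Then $\frac4{\pi^2}|p|^2\le\om(p)\le|p|^2$, where $|p|$ is the distance to $(2\pi/\ep)\bbZ^3$. For smooth periodic $g$ and $k\ge4$, Poisson summation gives
\be\label{poisson}
\Big|\sum_pg(p)-|\La|\int g(p)\frac{dp}{(2\pi)^3}\Big|\le C_kL^{3-k}\max_{|\alpha|=k}\int|\pa^\alpha g|\,dp .
\ee

\noindent\textbf{Convention}: The couplings $e,\la>0$ are fixed and arbitrary. Unless stated otherwise, constants $C,c>0$ depend only on $e,\la$. A length is \emph{dyadic} if it is $2^j\ep$ with $j\ge0$. We set $\ga=0.99$ and $\beta=4\ga-3=0.96$.

\section{Positivity}

\subsection{currents}

Write $\phi$ in polar coordinates and expand each bond factor by $e^{s\cos\theta}=\sum_nI_n(s)e^{in\theta}$. The integral over $\phi$ becomes
\be\label{current}
\sum_JW(J)e^{ieJ(A)},\qquad J(A)=\ep\sum_bJ_bA_b,\qquad W(J)\ge0 .
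\ee
The sum is over divergence free integer currents. Integrating over $A$ gives a probability measure $\langle\cdot\rangle_\ka$ on currents with weight $W(J)e^{-q_\ka(J)/2}$. Here $q_\ka(J)$ is the variance of $eJ(A)$ for the covariance $D_\ka=(d^Td+\ka^2)^{-1}$. For $\ka=0$ the integral over $a$ forces $J$ to annihilate constants, so $\langle\cdot\rangle_0$ is the limit $\ka\to0$. The next lemma is a form of the diamagnetic bound of \cite{BFS}.

\begin{lem}\label{gauss}
Let $f$ be transverse with mean zero. Then
\be
\nu(e^{\langle A,f\rangle})\le e^{\frac12\langle f,D_\ka f\rangle},\qquad
\nu(\langle A,f\rangle^2)=\langle f,D_\ka f\rangle-e^2\big\langle J(D_\ka f)^2\big\rangle_\ka .
\ee
For $\ka>0$ the same holds for all $f$ in the measure without gauge fixing.
\end{lem}

\begin{proof}
By (\ref{current}) the generating function is $e^{\frac12\langle f,D_\ka f\rangle}\langle e^{ieJ(D_\ka f)}\rangle_\ka$.
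\end{proof}

\begin{lem}\label{mono}
For every real $f$ and every $\ka>0$ we have $\langle J(f)^2\rangle_0\le\langle J(f)^2\rangle_\ka$.
\end{lem}

\begin{proof}
The form $-\pa q_\ka/\pa\ka^2$ is a sum of squares. So it suffices to prove, for the weight $We^{-q/2}$ with $q$ positive definite, that
\be\label{squares}
\Cov(J(f)^2,J(g)^2)\ge0 .
\ee

First take $W=1$, which is the case treated in \cite{RSD}. Let $J'$ be an independent copy. Given the class of $J+J'$ modulo twice the lattice of currents, $X=J+J'$ and $Y=J-J'$ are independent with the same law. Twice the covariance is the mean of $X(f)X(g)Y(f)Y(g)$, and this is an average of squares.

In general put $\rho_x=\sqrt\ep|\phi(x)|$. Then $W(J)$ is the integral of $\prod_{b=[x,y]}I_{J_b}(\rho_x\rho_y)$ against a product measure. For the two dimensional Bessel bridge from $\rho_x$ to $\rho_y$ in unit time one has \cite{Yor}
\[
I_n(\rho_x\rho_y)=I_0(\rho_x\rho_y)\,E\exp\Big(-\frac{n^2}2\int_0^1\rho(s)^{-2}ds\Big).
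\]
Put such a bridge on each bond, and replace the integral by $u_b=k^{-1}\sum_{0<j<k}\rho_b(j/k)^{-2}$. The resulting weights tend to $W(J)$ as $k\to\infty$ and are at most $W(0)$. By dominated convergence it is enough to prove (\ref{squares}) for them.

Given all the radii, $J$ has the Gaussian weight $\exp(-\frac12q(J)-\frac12\sum u_bJ_b^2)$. By the first case the conditional covariance is nonnegative. Also by the first case, the conditional means of $J(f)^2$ and $J(g)^2$ decrease in each $u_b$. Hence they are bounded increasing functions of the radii.

The density of the radii is a product of one variable functions, factors $I_0(k\rho\rho')$ for adjacent points, and the sum over $J$ of the Gaussian weight. Its logarithm has nonnegative mixed second derivatives. For $I_0$ this holds because $\log I_0(e^s)$ is convex, and for the sum it is the first case again. Under such a density increasing functions are positively correlated (the FKG inequality in the form of \cite{KR}). So the conditional means have nonnegative covariance, and (\ref{squares}) follows.
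\end{proof}

\subsection{transfer operators}

We need a local version $\tilde\nu$ of the measure, with partition function $\tilde Z$. For $\ka>0$ we simply omit the gauge fixing. For $\ka=0$ we use the monopole free Villain formulation \cite{SG}. Integrate $A$ modulo $2\pi/e\ep$, sum over real plaquette fields $F$ with $F\equiv dA$ modulo $2\pi/e\ep^2$ and $dF=0$, and replace $\|dA\|^2$ by $\|F\|^2$. The fluxes of $F$ through the three faces of the torus are $2\pi k/e$ with $k\in\bbZ^3$. For $\ka>0$ we set $k=0$.

\begin{lem}\label{local}
On gauge invariant observables $\nu=\tilde\nu(\cdot\,|\,k=0)$. Let $D\Phi$ be Lebesgue measure on Landau gauge fields, normalized by the $L^2$ metric. Up to a constant per site,
\be\label{jac}
\tilde Z[k=0]=\cJ\int\Theta e^{-S}D\Phi,\qquad
\cJ=\begin{cases}\ka/\sqrt{2\pi}&\ka>0\\ \frac e{2\pi}|\La|^{-1/2}\det'(-\Delta)^{1/2}&\ka=0.\end{cases}
\ee
The constant per site can be chosen, independently of $\La$, so that
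\be\label{flux}
\big|\log(\tilde Z[k=0]/Z)\big|\le C(1+|\log L|+\log M),\qquad \tilde\nu(k)\le e^{-c|k|^2/L}\tilde\nu(k=0).
\ee
\end{lem}

\begin{proof}
Let $n$ be the number of sites. For $\ka>0$ a rotation of $\phi$ decouples the longitudinal modes, which give $(2\pi/\ka^2)^{(n-1)/2}$. Reducing $a$ to the cell produces $\Theta$.

For $\ka=0$ the sector $k=0$ consists of real $A$ modulo closed forms with values in $(2\pi/e\ep)\bbZ$. So $A^\perp$ is free, $a$ ranges over the cell, and the longitudinal part ranges over $d\mathbb R^n/d((2\pi/e)\bbZ^n)$. The projection of $\bbZ^n$ onto mean zero vectors has covolume $n^{-1/2}$. Hence this quotient has volume $(2\pi\ep^{3/2}/e)^{n-1}n^{-1/2}\det'(-\Delta)^{1/2}$. This proves the first assertion and (\ref{jac}).

The integral in (\ref{jac}) equals $|\La|^{5/2}\det'(-\Delta/2\pi)^{-2}Z$. Cutting off $\log\om$ smoothly at $|p|\sim1/L$ and using (\ref{poisson}) gives $\log\det'(-\Delta)=c_\ep|\La|+O(1+|\log L|)$. The first bound follows.

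In the sector $k$ write $F=F_k+dA$ with $F_k$ constant. Then $\|F\|^2=\|F_k\|^2+\|dA\|^2$ and $\|F_k\|^2\ge c|k|^2/L$. Each term of (\ref{current}) only acquires a phase, and without the phase its integral over $A$ is nonnegative. The second bound follows.
\end{proof}

The local model also makes sense on rectangular tori with sides $L_1,L_2,L_3$. Integrate out the variables between two adjacent planes of sites, assigning to the layer half of the action in each plane. This gives a symmetric Hilbert--Schmidt operator $K$ with nonnegative kernel, and $\tilde Z=\Tr K^{L_1/\ep}$. Put $\fp=|\La|^{-1}\log\tilde Z$. Since Schatten norms decrease in the exponent,
\be\label{decrease}
\fp(L_1,L_2,L_3)\le\fp(L_1',L_2,L_3)\qquad\text{if }L_1'\le L_1\text{ and }L_1'/\ep\text{ is even.}
\ee
The periods of a tilted torus are also generated by $(5h,0,0)$, $(0,0,h')$, $(2h,h,0)$. So there $\tilde Z=\Tr(K^{h/\ep}U)$, where $K$ belongs to the cross section $5h\times h'$ and $U$ is a translation commuting with $K$.

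A subscript on $\tilde Z,\tilde\nu$ indicates the side of a cubic torus. Let $s$ and $L\ge2s$ be dyadic, and let $E$ be an event in a closed cube of side $s$. Then
\be\label{chess}
\tilde\nu_L(E)\le\tilde Z_{2s}[E]^{1/8}\,\tilde Z_L^{-(s/L)^3}.
\ee
Indeed $\tilde\nu_L$ is reflection positive in planes of sites. The chessboard estimate \cite{FILS} gives $\tilde\nu_L(E)\le\tilde\nu_L(E^*)^{(s/L)^3}$, where $E^*$ is the intersection of all reflected copies of $E$. In each direction $\tilde Z_L[E^*]$ is the trace of a power of a positive operator which represents a slab of thickness $2s$. Using $\Tr X^j\le(\Tr X)^j$ three times gives $\tilde Z_L[E^*]\le\tilde Z_{2s}[E]^{(L/2s)^3}$.

\subsection{a finite size criterion}

For dyadic $\ell\ge2\ep$ define $u(\ell)=\log\tilde Z_\ell-\frac18\log\tilde Z_{2\ell}$. It is nonnegative by (\ref{decrease}).

\begin{lem}\label{criterion}
There are absolute constants $u_0,C$ with the following property. Suppose $u=u(\ell)\le u_0$. Let $\La$ be cubic with $2\ell\le L\le4\ell$, or tilted with $2\ell\le h\le4\ell$. Then
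\begin{enumerate}
\item $u(2\ell)\le Cu^2$.
\item The laws under $\tilde\nu_\La$ and $\tilde\nu_{2\ell}$ of the fields in a cube of side $\ell$ differ by at most $Cu$ in total variation. Also $\tilde\nu_\La(k\ne0)\le Cu$.
\item Let $\La$ be cubic. If $|O|,|O'|\le1$ are localized in cubes of side at most $L/4$ at sup distance $y$, then their covariance under $\tilde\nu_\La$ is at most $C(Cu)^{y/\ell}$ in modulus.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=\ell/\ep$ and $\fp_0=\fp(2\ell,2\ell,2\ell)$. Suppose $L_2,L_3\in[2\ell,20\ell]$ and $|\fp(2\ell,L_2,L_3)-\fp_0|\le Cu^2\ell^{-3}$. By (\ref{decrease}), $\fp(\ell,L_2,L_3)\le\fp_0+u\ell^{-3}$. So for this cross section $\Tr K^{2n}\ge e^{-Cu}(\Tr K^n)^2$.

Since the kernel is nonnegative, $\|K\|$ is an eigenvalue with a nonnegative eigenvector. Normalize $\|K\|=1$, let $P$ project onto that vector, and let $\tau_i$ be the other eigenvalues. From $\Tr K^{2n}\le\Tr K^n$ we get $\Tr K^n\le e^{Cu}$, that is
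\be\label{pure}
\sum_i|\tau_i|^n\le Cu\equiv\tau^n .
\ee
Thus $K^j-P$ has norm at most $\tau^j$, and trace norm at most $\tau^j$ if $j\ge n$. An observable $|O|\le1$ in a slab is represented by an operator $\hat O$ whose kernel is dominated by that of a power of $K$, so $\|\hat O\|\le1$.

It follows that changing the first side from $2\ell$ to any value in $[2\ell,20\ell]$ changes $\fp$ by at most $Cu^2\ell^{-3}$. It changes expectations in a slab of thickness $\ell$ by at most $Cu$. Start from the cube of side $2\ell$ and do this in each direction in turn. We find that $|\fp-\fp_0|\le Cu^2\ell^{-3}$, the bound (\ref{pure}), and the comparison of laws hold for all rectangular tori with sides in $[2\ell,20\ell]$. The cube of side $4\ell$ gives part 1. Since $UP=P$, the comparisons of $\fp$ and of laws hold also for tilted tori, with any $h'\in[2\ell,20\ell]$.

The flux through a cross section commutes with $K$, and charge conjugation reverses it. The top eigenvalue is simple, so its eigenvector has zero flux. By (\ref{pure}) this flux vanishes except with probability $Cu$. For a cubic torus this proves part 2. For a tilted torus it treats the second coordinate direction, and also the first since $\Gamma$ is invariant under a quarter turn. In the third direction, the values of $\fp$ at $h'=2\ell,4\ell$ give (\ref{pure}) with $2n$ in place of $n$, which suffices. These three fluxes determine $k$.

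For part 3 take a direction in which the cubes are separated by $y$. Consider $\Tr(\hat OK^{j_1}\hat O'K^{j_2})$, where $j_1,j_2\ge y/\ep$ and $j_1+j_2\ge n$. Write $K^j=P+(K^j-P)$. The terms with one $P$ are at most $\tau^{y/\ep}$. By H\"older's inequality the term with no $P$ is at most $\sum|\tau_i|^{j_1+j_2}\le\tau^{y/\ep}$. The term with two is the product of the expectations, up to an error of the same size.
\end{proof}

\section{The flow}

\subsection{scale decomposition}

Fix a smooth nonincreasing $\chi$ which is $1$ on $[0,1]$ and $0$ on $[4,\infty)$. Put $\chi_t=\chi(\om/t^2)$ and $t_*=4/\ep$, so that $\chi_t=1$ for $t\ge t_*$. The kernel $f$ of $\chi_t$ satisfies
\be\label{kernel}
\|f\|_1+t^{-1}\|\pa f\|_1+t\||x|f\|_1\le C .
\ee
Let $\sC=\om^{-1}\mathsf P$ be the free covariance, where $\mathsf P$ is the transverse projection on $A$ and the identity on $\phi$. Put $\sC_t=\chi_t\sC$. The symbol $\dot\sC_t=\pa_t\sC_t$ is supported in $t^2\le\om\le4t^2$, and $|\pa^\alpha\dot\sC_t|\le C_\alpha t^{-3-|\alpha|}$.

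We realize $\Phi$ as $\Phi_{t_*}$, where the nonzero modes of $\Phi_t$ form a continuous Gaussian martingale with covariance $\sC_t$. The zero modes do not depend on $t$. Both $\bbE$ and $\nu$ extend to this process. Note that $\Phi_t$ only has modes with $\om\le4t^2$, and agrees with $\Phi$ on modes with $\om\le t^2$.

\subsection{effective potentials}

On the infinite lattice we solve the equation
\be\label{flow}
\pa_tV_t=-\tfrac12\Delta_{\dot\sC_t}V_t+\tfrac12\langle\nabla V_t,\dot\sC_t\nabla V_t\rangle,\qquad1\le t\le t_*,
\ee
to finite order. Here $\nabla$ is the gradient in $\Phi$ and $\Delta_G=\langle\nabla,G\nabla\rangle$. A term of degree $n$ in $\Phi$ and degree $j$ in $(\mu,\ka^2)$ has \emph{weight} $w=n+2j$. Apart from its monomial in $(\mu,\ka^2)$, it is given by a symbol $v(p_1,\dots,p_n)$ on $\sum p_i=0$. For $n=0$ the symbol is a constant per unit volume. We take
\[
V_t=\sum_{3\le w+2l\le500}V_{l,w,t},\qquad\sd=4-w-\ga l,
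\]
where $l$ counts loops. In the equation for $V_{l,w}$ the Laplacian acts on $V_{l-1,w+2}$, and the bilinear term has $l_1+l_2=l$ and $w_1+w_2=w+2$. The system is triangular if we order it first by $w+2l$ and then by $l$.

At $t=t_*$ the term $V_{0,w}$ is the part of weight $w$ in the Taylor series of $S_{cl}$. The terms with $l\ge1$ vanish at $t_*$ except for counter terms. We allow multiples of $\|\phi\|^2$ in $V_{1,2}$ and $V_{2,2}$, which add up to $\frac12\mu_\ep\|\phi\|^2$. We also allow constants in the terms with $n=0$ and $\sd>0$, which add up to $\mathcal E_\ep$. Note that $\mu_\ep$ does not depend on $\mu$ or $\ka$.

\begin{lem}\label{symbols}
Choose each counter term so that the corresponding symbol vanishes at zero momentum when $t=1$. Then for all $\alpha,R$
\be\label{power}
|\pa^\alpha v_t(p)|\le C_{\alpha,R}\,t^{\sd-|\alpha|}\qquad\text{if }1\le t\le t_*,\ \ |p_i|\le Rt .
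\ee
As $\ep\to0$ the symbols converge locally uniformly to rotation covariant limits.
\end{lem}

\begin{proof}
We use induction in the stated order. The symbols of the right side of (\ref{flow}) are then $O(t^{\sd-1-|\alpha|})$.

If $l=0$ the value at $t_*$ satisfies (\ref{power}). The momentum in $\dot\sC_s$ is a sum of external momenta, so only $t\le s\le Ct$ contributes when we integrate down from $t_*$. This gives (\ref{power}).

Now let $l\ge1$, so that $\sd\ne|\alpha|$. If $\sd<|\alpha|$ we integrate down from $t_*$, where $\pa^\alpha v=0$. If $n=0$ and $\sd>0$ we integrate up from $t=1$. Invariance under constant phases and charge conjugation excludes terms with $n=1$ and terms $A\phi$. What remains is $v(0)$ for $(l,w)=(1,3),(1,2),(2,2)$, and $\pa v(0)$ for $(1,2)$, all with $j=0$. Once these are bounded, Taylor's formula gives (\ref{power}).

The same two symmetries show that no cubic polynomial in constant fields is invariant, so $v(0)=0$ for $(1,3)$. Spatial inversion makes the $\phi\phi$ symbol even. It makes the $AA$ symbol even up to the phases which move $A$ to the midpoints of bonds. Hence $|\pa v(0)|\le C\ep|v(0)|$. For $w=2$ we integrate $v(0)$ up from $t=1$. The initial value for $\phi\phi$ is zero. We must show that the initial value for $AA$ is bounded and convergent, and here gauge invariance enters.

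Put $\mu=\ka=0$. The potential at $t=1$ is the sum of connected graphs with vertices from $V$ and lines $\sC-\sC_1$. The scalar line is $G=(1-\chi_1)/\om$. Evaluate at the constant field $(a,0)$, using
\[
V(a+A,\phi)=\tfrac12\langle\phi,\delta_a\phi\rangle+V(A,e^{iea\cdot x}\phi),\qquad\delta_a(p)=\om(p+ea)-\om(p).
\]
The one loop graphs add up to $(2\pi)^{-3}\int\log(1+G\delta_a)dp$. With $g=(1-\chi_1)\log\om$ we may subtract $g(p+ea)-g(p)$ from the integrand, since its integral is zero. For small $a$ the integrand then vanishes unless $\om\le5$. So the second derivative in $a$ is bounded and convergent.

In the two loop graphs, sum the insertions of $\delta_a$ and shift the scalar momenta. The result is the two loop vacuum term with $G$ replaced by
\[
G(p)+\eta_a(p)=\Big(\frac G{1+G\delta_a}\Big)(p-ea).
\]
Again $\eta_a$ is supported in $\om\le5$, and its derivatives in $a$ are bounded and convergent. By the semigroup property of Gaussian convolution this vacuum term equals
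\[
V_{2,0,1}+\tfrac12\Delta_{\eta_a}V_{1,2,1}+\tfrac18\Delta^2_{\eta_a}V_{0,4,1}.
\]
There is no term quadratic in $V_{0,3}$, because $\eta_a$ acts only on $\phi$ and $V_{0,3}$ vanishes at $A=0$. Only earlier symbols at bounded momenta occur, so the claim follows.

Convergence of all symbols and their derivatives follows along the same induction by dominated convergence. The limits obey the same recursion with $\om=p^2$. Its data are the continuum vertices and the $AA$ values at $t=1$, and the latter are multiples of $\delta_{ij}$ by cubic symmetry. So the limits are rotation covariant.
\end{proof}

\subsection{bounded fields}

We use the same symbols on every torus. Multiplied by $\prod\chi_{2t}(p_i)$, a symbol has a kernel with $L^1$ norm $O(t^\sd)$, by (\ref{power}). So for fields with modes in $\om\le4t^2$, each term of $V_t$ with $n\ge1$ satisfies
\be\label{holder}
|V_{l,w,t}(\Phi_1,\dots,\Phi_n)|\le Ct^\sd M^{2j}\prod\|\Phi_i\|_{q_i},\qquad\sum q_i^{-1}=1 .
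\ee
Call $T\le t_*$ \emph{admissible} if $M\le T^\ga$ and either $L\ge T^{-\ga}$ or $T=t_*$. Define
\[
[\Phi]_t=\int(1+t^{-\ga}|\Phi|)^{10^6},\qquad
\cS_T=\{\|\Phi_t\|_\infty\le C_1t^\ga\text{ for }T\le t\le t_*\}.
\]
The constant $C_1\ge2/\sqrt\la$ in the small field region $\cS_T$ is fixed in lemma \ref{reduce}.

\begin{lem}\label{small}
For admissible $T$
\begin{align}
\bbE[1_{\cS_T}e^{-V}|\Phi_T]&\le\exp\big(-V_T(\Phi_T)+C|\La|/T\big),\label{up}\\
\bbE[e^{-V}|\Phi_T]&\ge\exp\big(-V_T(\Phi_T)-C[\Phi_T]_T/T\big).\label{down}
\end{align}
\end{lem}

\begin{proof}
By Taylor's formula $|V-V_{t_*}|\le C\ep^{497}\|\Phi\|_{501}^{501}\le C[\Phi]_{t_*}/t_*$. This settles $T=t_*$. Otherwise let $\mathcal R_t$ be the left side of (\ref{flow}) minus the right side, computed on the torus. It has two parts. The first consists of bilinear terms with $w+2l>500$. Each is at most $Ct^{\sd-1+\ga w}[\Phi_t]_t$, and $\sd-1+\ga w\le3-(w+2l)/100$. The second is the difference between the sum and the integral in the Laplacian. By (\ref{poisson}) its symbols carry an extra factor $(tL)^{-500}\le t^{-5}$. Hence
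\be\label{rem}
|\mathcal R_t(\Phi_t)|\le Ct^{-2}[\Phi_t]_t .
\ee
By It\^o's formula $\exp(-V_t(\Phi_t)+\int_T^t\mathcal R_sds)$ is a positive local martingale, and so a supermartingale. With (\ref{rem}) this gives (\ref{up}).

For (\ref{down}) let $g_t=\chi_{2t}\nabla V_t(\Phi_t)$. By the kernel bound behind (\ref{holder}) and duality, $\|g_t\|_{500}\le Ct^{1+2\ga}[\Phi_t]_t^{1/500}$. Let $\bar g_t(x)=g_t(x)$ if $|g_t(x)|\le t^{2+\ga}$, and $\bar g_t(x)=0$ otherwise. Then
\be\label{clip}
\|g_t-\bar g_t\|^2\le t^{4+2\ga}\int|t^{-2-\ga}g_t|^{500}\le Ct[\Phi_t]_t .
\ee
Use Girsanov's theorem to give $\Phi_t$ the bounded drift $-\dot\sC_t\bar g_t$ for $t\ge T$, and call the new conditional expectation $\bbE'$. By Jensen's inequality and It\^o's formula,
\[
\begin{split}
-\log\bbE[e^{-V}|\Phi_T]&\le\bbE'\Big[V+\frac12\int_T^{t_*}\langle\bar g_t,\dot\sC_t\bar g_t\rangle dt\Big]\\
&=V_T+\bbE'\Big[V-V_{t_*}+\int_T^{t_*}\Big(\mathcal R_t+\frac12\langle g_t-\bar g_t,\dot\sC_t(g_t-\bar g_t)\rangle\Big)dt\Big].
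\end{split}
\]
On $L^2$ and $L^\infty$ the norm of $\dot\sC_t$ is $O(t^{-3})$. So $\Phi_t(x)-\Phi_T(x)$ is now $O(t^\ga)$ plus a Gaussian of variance $O(t)$, and $\bbE'[\Phi_t]_t\le C[\Phi_T]_T$. Now (\ref{rem}) and (\ref{clip}) give (\ref{down}).
\end{proof}

Let $\xi=\chi(\|\Phi_T\|^2_\infty/C_1^2T^{2\ga})$. Our \emph{bounded field approximation} is the integral $Z^T=\bbE\,\xi e^{-V_T(\Phi_T)}$ together with the corresponding law $\nu^T$ of $\Phi_T$. If $\eta=\nu(\cS_T^c)+|\La|/T$ is small, then
\be\label{approx}
|\log(Z/Z^T)|+\|\mathrm{Law}_\nu(\Phi_T)-\nu^T\|_{TV}\le C\eta .
\ee
Indeed (\ref{up}) gives $Z\le e^{C\eta}Z^T$, and (\ref{down}) gives $Z\,\mathrm{Law}_\nu(\Phi_T)\ge e^{-C\eta}Z^T\nu^T$.

\begin{lem}\label{lower}
If $\ep\le\ell\le L$ and $M\le\ell^{-\ga}$, then $\log Z$ and $\log\tilde Z[k=0]$ are at least $-C(L/\ell)^3\ell^{-1/10}$.
\end{lem}

\begin{proof}
The scale $T=\min(\ell^{-1/\ga},t_*)$ is admissible. Use $\Theta\ge1$ and restrict to $|a|,|\phi_0|\le1$, a set of volume at least $c\min(1,L^{-3})$. Under the resulting normalized measure $T^{-1/2}\Phi_T(x)$ has bounded moments. Terms with $l=0$ have $n\ge2$, so by (\ref{holder}) their means are $O(|\La|T^3)$. The other terms have means $O(|\La|T^{4-\ga})$, and $T^{4-\ga}\le\ell^{-3-1/10}$. Apply (\ref{down}), Jensen's inequality, and (\ref{flux}).
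\end{proof}

\subsection{comparison with the classical action}

Put $S_0=\frac12\|dA\|^2+\frac12\|\pa_A\phi\|^2$ and $\si=T^{\ga-1}$. The nonzero modes of $\Phi_T$ have density proportional to $e^{-Q}$, where $Q=\frac12\langle\Phi,\sC_T^{-1}\Phi\rangle\ge\frac12\|\pa\Phi\|^2$.

\begin{lem}\label{coercive}
Let $\La$ be cubic, $T$ admissible, and $1\le LT^\ga\le R$. Let $\Phi$ be a value of $\Phi_T$ with $\|\Phi\|_\infty\le2C_1T^\ga$. With constants depending on $R$, the number of modes is at most $C\si^{-3}$ and
\begin{gather}
\|\pa\Phi\|^2+|a|^2\|\phi\|^2+\|A^\perp\|_4^4\le CS_0,\label{co1}\\
\big|\tfrac12\|\pa\Phi\|^2+V_T-S_{cl}\big|\le C\si\big(S_0+\|\phi\|_4^4+M^4|\La|\big)+C\si^{-4}.\label{co2}
\end{gather}
\end{lem}

\begin{proof}
The count follows from $TL\le R/\si$. By Poincar\'e's inequality $\|\Phi\|_\infty\|A^\perp\|\le C\|dA\|$. This bounds $\|A^\perp\|_4^4$ and gives $\|\pa_a\phi\|^2\le CS_0$. Since $|ea_i|\le\pi/L$ we have $\om(p+ea)\ge c(\om(p)+|a|^2)$ for $p\in\Gamma^*$, and (\ref{co1}) follows.

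The terms with $l\ge1$ are $O(|\La|T^{4-\ga})=O(\si^{-4})$. The term $V_{0,3}$ does not flow, and
\[
|V_{0,4,T}-V_{0,4,t_*}|=\tfrac12\langle\nabla V_{0,3},(\sC-\sC_T)\nabla V_{0,3}\rangle\le CT^{-2}\|\Phi\|^2_\infty\|\pa\Phi\|^2\le C\si^2S_0 .
\]
A term with $l=0$ and $w\ge5$ has coefficient $O(T^{4-w})$ and $w$ factors chosen from $\phi,A^\perp,a,M$. Bounding all but four of them by $CT^\ga$ gains a factor $\si$. If the term contains $\phi$, keep two factors $\phi$ among the four. Then (\ref{holder}) gives
\[
C\si\big(\|\phi\|_4^4+\|A^\perp\|_4^4+(|a|^2+M^2)\|\phi\|^2\big).
\]
A tree without $\phi$ is a chain of at least two vertices $\ka^2A^2$, and there we keep $M^4$. The Taylor remainder of $S_{cl}$ beyond weight four obeys the displayed bound, since $\ep\le4/T$. Now use (\ref{co1}).
\end{proof}

\section{Large fields}

\subsection{block averages}

A \emph{block} is a cube in one of the nested dyadic partitions of $\ep\bbZ^3$. We write $g_B$ for the average of $g$ over $B$, and $B^+$ for the concentric cube with three times the side. Fields are extended periodically.

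\begin{lem}\label{haar}
\begin{enumerate}
\item Suppose $|g_B|\le s^{-\ga}$ for all blocks of side $s\le r$ in a union of blocks of side $r$ containing the support of $f$. Then
\be\label{dual}
\Big|\int fg\Big|\le Cr^{-\ga}(\|f\|_1+r\|\pa f\|_1).
\ee
\item Let $B$ have side $\ell$, and let $g$ be harmonic within distance $\ell-3\ep$ of $B$. If $|g_{B'}|\le(\ell/s)^\ga$ for all blocks $B'\subset B^+$ of side $s\le\ell$, then $|g|\le C$ on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f_s$ be $f$ averaged over blocks of side $s$. Then $\int fg=\int f_rg_r+\sum_{s<r}\int(f_s-f_{2s})g_s$. By Poincar\'e's inequality $\|f_s-f_{2s}\|_1\le Cs\|\pa f\|_1$. Summing over $s$ gives (\ref{dual}), since $\ga<1$.

Part 2 is immediate if $\ell\le100\ep$. Otherwise let $G$ be the Green's function of $-\Delta$ on $\ep\bbZ^3$, cut off smoothly between distances $\ell/4$ and $\ell/2$. Put $f=\delta_0+\Delta G$, so that $g=f*g$ on $B$. Differences of order $j\le2$ of the Green's function are $O(|x|^{-1-j})$ \cite[section 1.5]{Law}. Hence $\|f\|_1+\ell\|\pa f\|_1\le C$, and part 1 applies.
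\end{proof}

Let $B$ be a block of side $\ell$. The \emph{large field event} $E_B$ is the event that in some gauge on $B^+$ we have $d^TA=0$ at interior sites and
\be
|\phi_B|\ge\ell^{-\ga},\qquad|A_{B'}|\le(1+2\pi/e)\,\ell^{-1}(\ell/s)^\ga\quad\text{for all }B'\subset B^+\text{ of side }s\le\ell .
\ee
In the Villain formulation $A$ here is a real representative with $dA=F$ on $B^+$. The event is gauge invariant and is localized in a cube of side $4\ell$.

Let $\cG_r$ be the event that in Landau gauge $|A^\perp_B|,|\phi_B|\le s^{-\ga}$ for all blocks of side $s\le r$ in $[-3L,3L]^3$. For $r\le L/8$, on this event (\ref{dual}) holds for $g=A^\perp,\phi$ and any $f$ on the torus. To see this, multiply $f$ by a product of tent functions of width comparable to $L$ whose translates by $\Gamma$ sum to one.

\begin{lem}\label{reduce}
There is a choice of $C_1$ with the following property. Let $T\le t_*$ and $L\ge T^{-\ga}$. Let $r$ be the least dyadic length with $r\ge1/T$, and assume $8r\le\min(1,L)$. Suppose $\nu(E_B)\le X\exp(-c's^{-\beta})$ for all blocks of side $s\le r$, where $X\ge1$. Then, with constants depending on $c'$,
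\[
\nu\big((\cG_r\cap\cS_T)^c\big)\le CX(TL)^3\exp(-cT^\beta).
\]
\end{lem}

\begin{proof}
By lemma \ref{gauss}, $\nu(|A^\perp_B|>s^{-\ga})\le C\exp(-cs^{1-2\ga})$, and $2\ga-1>\beta$. Suppose this happens for no block of side at most $r$ in $[-4L,4L]^3$. Then $|\phi_B|>s^{-\ga}$ implies $E_B$, as Landau gauge itself shows. A union bound gives the estimate for $\cG_r$.

On $\cG_r$ we have $\|\chi_t\Phi\|_\infty\le Ct^\ga$ for $T\le t\le t_*$. This follows from (\ref{kernel}), from (\ref{dual}) at a scale comparable to $1/t$, and from $|a|\le CT^\ga$.

The process $\zeta_t=\Phi_t-\chi_t\Phi$ is independent of $\Phi$. So its law under $\nu$ is its Gaussian law, which we compute with the zero modes removed. For $s\le t\le2s$ we have $\chi_t\Phi=\chi_t\Phi_{4s}$, and so $\|\zeta_t\|_\infty\le C\sup_{t'\le4s}\|\Phi_{t'}\|_\infty$. By Bernstein's inequality these sup norms are controlled by the values at $C(sL)^3$ points. At each point we have a Gaussian martingale with variance $O(s)$. So the supremum exceeds $s^\ga$ with probability at most $C(sL)^3\exp(-cs^{2\ga-1})$. Sum over $s=2^jT$ and take $C_1$ large.
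\end{proof}

\subsection{induction on the size of the torus}

\begin{lem}\label{induct}
There are $c_0,C_2$ such that if $B$ is a block of side $\ell$ and $\ell^{-\ga}\ge C_2M$, then
\be\label{hyp}
\tilde Z_{8\ell}\le\exp(c_0\ell^{-\beta}),\qquad\tilde Z_{8\ell}[E_B]\le\exp(-c_0\ell^{-\beta}),
\ee
and for all dyadic $L\ge8\ell$
\be\label{rare}
\tilde\nu_L(E_B)\le\exp(-c_0\ell^{-\beta}/9).
\ee
\end{lem}

\begin{proof}
The constant $C_2$ is chosen last, and making it large makes $\ell$ small. Then (\ref{rare}) follows from (\ref{hyp}), (\ref{chess}) with $s=4\ell$, and lemma \ref{lower}. We prove (\ref{hyp}) by induction on $\ell$, working on the torus of side $8\ell$. Put $T=\ell^{-1/\ga}$ and
\[
Y=C(M^4\ell^3+\ell^{-1/10}).
\]
Since $M^4\ell^3\le C_2^{-4}\ell^{-\beta}$, this is as small a multiple of $\ell^{-\beta}$ as we like. By (\ref{flux}) the passage from $Z$ to $\tilde Z[k=0]$ costs at most $e^Y$, and the other sectors have relative weight $O(e^{-c/\ell})$. So it suffices to show, with an absolute constant $c_1\le1$, that
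\be\label{goal}
Z\le e^Y,\qquad Z[E_B]\le\exp(Y-\la c_1\ell^{-\beta}/16).
\ee
We then take $c_0=\la c_1/32$.

\medskip
\noindent(1.) Suppose $T>t_*$. This includes the first case $\ell=\ep$. By lemma \ref{symbols}, $|\mu_\ep|\le Ct_*^{2-\ga}$ and $|\mathcal E_\ep|\le Ct_*^{4-\ga}$. Hence
\be\label{crude}
S\ge\tfrac12\|dA\|^2+\tfrac18\la\|\phi\|_4^4-C|\La|(M^4+t_*^{4-\ga}).
\ee
There are $O(\ell^{-0.04})$ sites. Each contributes at most a power of $1/\ell$ to the Gaussian normalization and to the integral of $\exp(-\frac\la{16}\|\phi\|_4^4)$. So $Z[\|\phi\|_4^4\ge y]\le\exp(Y-\la y/16)$ for $y\ge0$. On $E_B$ we have $\|\phi\|_4^4\ge\ell^{-\beta}$, and (\ref{goal}) follows.

\medskip
\noindent(2.) Suppose $T\le t_*$. Then $T$ is admissible, and the length $r\le4/T$ in lemma \ref{reduce} is much less than $\ell$. The inductive hypothesis (\ref{rare}) and that lemma give
\be\label{bad}
\nu\big((\cG_r\cap\cS_T)^c\big)\le C\exp(-c\ell^{-\beta/\ga}).
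\ee
By lemma \ref{coercive}, on $\cS_T$ we have $Q+V_T\ge cQ+\frac18\la\|\phi_T\|_4^4-Y$. We use half of the quartic term to integrate over $\phi_0$. The zero modes give a power of $1/\ell$, and the other modes give at most $\exp(C\si^{-3})$. So (\ref{up}) yields
\be\label{tail}
Z\big[\cS_T\cap\{\|\phi_T\|_4^4\ge y\}\big]\le\exp(Y-\la y/16).
\ee
Taking $y=0$ and using (\ref{bad}) gives the first bound in (\ref{goal}).

Now suppose $E_B\cap\cG_r$ holds, where we may take $B$ at the origin. The gauge in $E_B$ differs from Landau gauge by a function $\theta$ which is harmonic inside $B^+$. In both gauges $|A_{B'}|\le C\ell^{-1}(\ell/s)^\ga$. For Landau gauge and $s>r$ this uses $r^{-\ga}\le1/\ell$. By lemma \ref{haar}, $|\pa\theta|\le C/\ell$ on $B$. Thus $f=\ell^{-3}1_Be^{ie\theta}$ satisfies
\[
\Big|\int f\phi\Big|\ge\ell^{-\ga},\qquad\|\pa f\|_1\le C/\ell .
\]
By (\ref{kernel}) the function $f'=(1-\chi_{T/2})f$ has $\|f'\|_1+r\|\pa f'\|_1\le C/T\ell$. So by (\ref{dual})
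\[
\Big|\int f'\phi\Big|\le CT^{\ga-1}\ell^{-1}=C\ell^{(1-\ga)^2/\ga}\ell^{-\ga}\le\tfrac12\ell^{-\ga}.
\]
Since $\chi_{T/2}\phi=\chi_{T/2}\phi_T$ we conclude that $\frac12\ell^{-\ga}\le C\ell^{-3/4}\|\phi_T\|_4$, with $C$ absolute. That is, $\|\phi_T\|_4^4\ge c_1\ell^{-\beta}$. The second bound in (\ref{goal}) now follows from (\ref{tail}) and (\ref{bad}), because $\beta/\ga>\beta$.
\end{proof}

\section{The main theorem}

\subsection{the theorem}

\begin{thm}\label{main}
Let $e,\la>0$ and $\mu\in\mathbb R$ be arbitrary, let $\ka=0$, and take the counter terms of lemma \ref{symbols}. For sufficiently small $\ep$ the following hold, with constants depending also on $\mu$.
\begin{enumerate}
\item $e^{-C|\La|}\le Z\le e^{C|\La|}$ for all cubic tori with $L\ge1$.
\item Let $L$ lie in a compact subset of $(0,\infty)$. With constants depending on this set, for $T_0\le T\le t_*$
\[
\nu(\cS_T^c)\le Ce^{-cT^\beta},\qquad|\log(Z/Z^T)|+\|\mathrm{Law}_\nu(\Phi_T)-\nu^T\|_{TV}\le C/T .
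\]
\item Let $\ep\to0$ and $L\to L_0\in(0,\infty)$ through cubic tori. Then $Z$ has a finite positive limit. The field $(A,\phi)$, tested against smooth functions, converges in law and with all moments. The same holds through tilted tori, and the two limits differ by a rotation through $\arctan\frac12$.
\end{enumerate}
\end{thm}

\noindent\textbf{Remark}. Part 2 says that the full theory is described at scale $T$ by a bounded field effective action, with an error uniform in $\ep$. Our effective action uses a smooth momentum cutoff. We do not identify it with the block spin action of \cite{Dim15}, nor our counter terms with the ones chosen there.

\subsection{proof of the theorem}

Choose a dyadic $\ell_0$, bounded below independently of $\ep$, with $\ell_0^{-\ga}\ge C_2M$ and $100\ell_0\le L$. By (\ref{hyp}) and (\ref{decrease}), $\fp\le C$ for every rectangular torus with sides at least $8\ell_0$. Together with (\ref{flux}) and lemma \ref{lower} this proves part 1.

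For part 2 let $B$ have side $s\le\ell_0$. Let $\hat E$ represent a slab of thickness $4\ell_0$ with the indicator of $E_B$ inserted. In Hilbert--Schmidt norms,
\[
\tilde Z[E_B]=\Tr(\hat EK^jU)\le\|\hat E\|_2\|K^j\|_2,
\]
where $U=1$ for a cubic torus. Here $\|K^j\|_2^2$ is a rectangular partition function, so it is bounded. Also $\|\hat E\|_2^2$ is at most $\tilde Z[E_B]$ for the rectangular torus with this side replaced by $8\ell_0$. Repeating in the other two directions gives $\tilde Z[E_B]\le C\tilde Z_{8\ell_0}[E_B]^{1/8}$. By (\ref{rare}) and lemma \ref{lower}, $\nu(E_B)\le C\exp(-cs^{-\beta})$. Now lemma \ref{reduce} and (\ref{approx}) give part 2.

For part 3 fix $T$. Then $Z^T$ and $\nu^T$ are given by integrals over a bounded set of finitely many Fourier coefficients. The covariance, the cell for $a$, and the cutoff $\xi$ converge, and so does $V_T$ by lemma \ref{symbols}. Hence $Z^T$ converges and $\nu^T$ converges weakly. All the limiting ingredients are rotation covariant, so the cubic and tilted limits differ by the stated rotation. Letting $T\to\infty$ in part 2, we find that $Z$ converges, and so does the joint law of any finite set of Fourier coefficients.

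It remains to bound moments. Let $\|f\|_{C^1}\le1$. On $\cG_r$ we have $|\langle f,\Phi\rangle|\le CT^\ga$, so this fails with probability at most $Ce^{-cT^\beta}$ for $T_0\le T\le t_*$. By (\ref{crude}) and lemma \ref{lower}, $\nu(\exp\frac\la{16}\|\phi\|_4^4)\le\exp(C\ep^{-4})$. With lemma \ref{gauss} this bounds each moment of $\langle f,\Phi\rangle$ by a power of $1/\ep$. By the Schwarz inequality the range beyond $Ct_*^\ga$ is then negligible. So every moment is bounded uniformly in $\ep$ and $f$. Approximating $f$ by trigonometric polynomials completes the proof. \qed

\section{The two phases}

\subsection{the theorem}

The photon propagator $\hat D(p)$, $p\ne0$, is the symbol of the covariance of $A^\perp$ under $\nu$. It is a matrix on the transverse plane, and it equals $1/\om(p)$ for the free field.

\begin{thm}\label{phases}
Let $e,\la>0$ be arbitrary and $\ka=0$. Given $0<\delta<1$ there is $m_0$ such that the following hold for $m\ge m_0$, $\ep\le m^{-2}$, and all cubic tori with $L\ge1$.
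\begin{enumerate}
\item (Coulomb phase) If $\mu=m^2$, then
\be
\frac{1-\delta}{\om(p)}\le\hat D(p)\le\frac1{\om(p)}\qquad\text{for }0<|p|\le m .
\ee
\item (Higgs phase) If $\mu=-m^2$, then $\hat D(p)\le C/(\om(p)+m^2)$. If $|O|,|O'|\le1$ are gauge invariant and localized in cubes of side at most $L/4$ at distance $y$, then
\be\label{cluster}
|\Cov(O,O')|\le Ce^{-cmy}.
\ee
\item If $\mu=-m^2$, then $F=dA$ converges in law and with all moments as $\ep\to0$ and $L\to\infty$ in any manner. The limit is a nonzero random tempered distribution with $\langle e^{F(f)}\rangle\le e^{\|f\|^2/2}$. It is Euclidean invariant, reflection positive, and satisfies (\ref{cluster}).
\end{enumerate}
\end{thm}

\noindent\textbf{Remarks}.
\begin{enumerate}
\item By lemma \ref{gauss} the law of $F$ has limit points as $\ep\to0$ and $L\to\infty$, for every $\mu$. In part 1 the spectral density of any limit point lies between $1-\delta$ and $1$ times the transverse projection, for $|p|\le m$. It cannot be continuous at $p=0$, so the correlations are not integrable and there is no mass gap.
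\item In part 3 the decay rate is the same for all local observables. So the reconstructed Hamiltonian has a unique vacuum and a gap of at least $cm$.
\end{enumerate}

\subsection{a semiclassical estimate}

We verify the criterion of lemma \ref{criterion} in two cases:
\[
\begin{array}{lllll}
\text{(P)}&\mu=m^2,&\ka=m,&v=0,&m_A=m,\\
\text{(H)}&\mu=-m^2,&\ka=0,&v=m/\sqrt\la,&m_A=ev .
\end{array}
\]
In both cases the constant field $\Phi_*=(0,v)$ minimizes $S_{cl}$. Define $T$ by $T^\ga=4C_2m$, so that $\si$ is comparable to $m^{-1/99}$.

\begin{lem}\label{laplace}
Fix $R\ge10$ and let $\ell$ be dyadic with $R\le m\ell<2R$. Let $m\to\infty$ with $\ep\le m^{-2}$. Then in both cases
\[
u(\ell)\le C/R+o(1)
\]
uniformly in $\ep$, with $C$ independent of $R$. On the cubic torus of side $2\ell$, the law under $\nu$ of the modes of $A$ with $\om\le T^2$ is within $o(1)$ in total variation of the transverse Gaussian law with covariance $(\om+m_A^2)^{-1}$.
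\end{lem}

\begin{proof}
Let $L=\ell$ or $2\ell$. Until the last paragraph constants may depend on $R$. By lemmas \ref{induct} and \ref{reduce}, $\nu(\cS_T^c)\to0$. By (\ref{flux}) and (\ref{approx}) we may therefore drop the sectors $k\ne0$ and work with $Z^T,\nu^T$. In case (H) we rotate by a constant phase to make $\phi_0\ge0$, with measure $2\pi\phi_0d\phi_0$. Put
\[
\psi=\Phi_T-\Phi_*,\qquad N^2=Q+m^2\|\psi\|^2,\qquad\cI=Q+V_T(\Phi_T)-V_T(\Phi_*).
\]
All estimates are made on the support of $\xi$.

\medskip
\noindent(1.) We claim that $S_{cl}(\Phi_T)-S_{cl}(\Phi_*)\ge c(\|\pa\psi\|^2+m^2\|\psi\|^2)$. In case (P) this follows from (\ref{co1}). In case (H) the difference is
\[
S_0+\tfrac14\la\||\phi|^2-v^2\|^2\ge S_0+\tfrac14m^2\||\phi|-v\|^2 .
\]
The nonzero modes are controlled by (\ref{co1}) and Poincar\'e's inequality. For the zero modes use (\ref{co1}) and
\[
|\La|^{1/2}|\phi_0-v|\le\||\phi|-v\|+\|\phi-\phi_0\|,\qquad|\La|^{1/2}v|a|\le|a|\|\phi\|+Cm\||\phi|-v\| .
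\]
This proves the claim. Since $M^4|\La|\le Cm$ and $\si^{-4}\le\si m$, the bound (\ref{co2}) now gives
\be\label{global}
\cI\ge cN^2-C\si m .
\ee

\medskip
\noindent(2.) Next expand around $\Phi_*$. The $l=0$ part of $V_T$ is a sum of trees with lines $\sC-\sC_T$, and these vanish for $\om\le T^2$. So its gradient at $\Phi_*$ is the classical one, namely zero. Its Hessian at $\Phi_*$ is a multiplier $H(p)$. On transverse fields $V_{0,3}$ does not contribute to it, so $|\pa^\alpha H|\le Cm^2T^{-|\alpha|}$ for $\om\le4T^2$.

The lines in a tree contributing to $H(p)$ carry momentum $0$ or $\pm p$. Hence for $\om\le T^2$ it equals the classical mass matrix $H_0$. In case (P), $H_0=m^2$. In case (H), $H_0$ is $m_A^2$ on $A$, $2m^2$ on $\mathrm{Re}\,\phi$, and $0$ on $\mathrm{Im}\,\phi$. Since $m\ll T$, and $\mathrm{Im}\,\phi$ has no zero mode in case (H), the form $\cI_2=Q+\frac12\langle\psi,H\psi\rangle$ is comparable to $N^2$.

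By Sobolev's and H\"older's inequalities $\|\psi\|_6\le CN$, $\|\psi\|_3\le Cm^{-1/2}N$, and $\|\psi\|_1\le Cm^{-5/2}N$. The cubic remainder of $V_{0,3}$ is at most $C\|\psi\|_6\|\psi\|_3\|\pa\psi\|$. By (\ref{holder}) that of the other trees is at most $Cm\|\psi\|_3^3$. The terms with $l\ge1$ change by at most $CT^2\|\psi\|_1$. Thus
\be\label{taylor}
|\cI-\cI_2|\le Cm^{-1/2}(N^3+\si^{-2}N).
\ee

Use (\ref{global}) when $N^2$ exceeds a large multiple of $\si m$, and (\ref{taylor}) otherwise. This gives $\cI\ge cN^2-1$ everywhere. The dimension is $O(\si^{-3})$, so the region $N>\si^{-2}$ is negligible for both $e^{-\cI}$ and $e^{-\cI_2}$. For $N\le\si^{-2}$ we have $|\cI-\cI_2|\le Cm^{-1/2}\si^{-6}\to0$ and $\|\psi\|_\infty\le CT^{1/2}N=o(m)$. There $\xi=1$, $a$ is well inside its cell, $\Theta\to1$, and in case (H) $\phi_0/v\to1$. So we may replace the integral by the unrestricted Gaussian integral of $e^{-\cI_2}$. This proves the statement about the law.

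\medskip
\noindent(3.) Factors $e^{c|\La|}$ with the same $c$ for both tori cancel in $u(\ell)$, and we omit them. One such factor is $e^{-V_T(\Phi_*)}$. Relative to the free measure, the nonzero modes give $\prod_p\det(1+\sC_TH)^{-1/2}$. The function
\[
g=\log\det(1+\sC_TH)-\log\det(1+\sC H_0)
\]
vanishes for $\om\le T^2$, and $|\pa^\alpha g|\le C|p|^{-4}$ for $|\alpha|=4$. By (\ref{poisson}) we may replace $\sC_TH$ by $\sC H_0$, at the cost of a factor $e^{c|\La|+O(1/TL)}$. So by (\ref{jac}), up to a factor $1+o(1)$,
\[
\tilde Z=\cJ'\int\exp\big(-\tfrac12\langle\psi,(-\Delta+H_0)\psi\rangle\big)D\psi .
\]
In case (P), $\cJ'=\cJ$. In case (H), $\cJ'=2\pi v|\La|^{1/2}\cJ=m_A\det'(-\Delta)^{1/2}$, and the zero mode of $\mathrm{Im}\,\phi$ is omitted.

The gauge field has two components at $p\ne0$ and three at $p=0$. It gives $\sqrt{2\pi}\,m_A^{-1}\det(-\Delta+m_A^2)^{-1}$. In case (H) the field $\mathrm{Im}\,\phi$ gives $(2\pi)^{-1/2}\det'(-\Delta)^{-1/2}$. All prefactors cancel, and what is left is
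\[
\text{(P)}\quad\det(-\Delta+m^2)^{-2},\qquad\quad\text{(H)}\quad\det(-\Delta+m_A^2)^{-1}\det(-\Delta+2m^2)^{-1/2}.
\]
By (\ref{poisson}) with $k=4$ the logarithm of each determinant is $c|\La|+O(1/mL)$, with a constant independent of $R$. Hence $u(\ell)\le C/R+o(1)$.
\end{proof}

\subsection{proof of the theorem}

\subsubsection{decay of correlations}

Consider either case (P) or (H). Fix $R$ large and then take $m$ large, so that $u(\ell)$ is small. Iterating part 1 of lemma \ref{criterion} gives $Cu(2^j\ell)\le\exp(-2^j)$. The other parts then give three facts.
\begin{itemize}
\item The bound (\ref{cluster}) holds for $\tilde\nu$. In case (P) it does not require gauge invariance.
\item We have $\tilde\nu(k\ne0)\le Ce^{-cmL}$. So (\ref{cluster}) also holds for $\nu$.
\item On two tori with sides at least $L'\ge1$, cubic or tilted, the laws in a cube of side $L'/10$ differ by at most $Ce^{-cmL'}$.
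\end{itemize}
The constants in these facts are now fixed. We may also use lemma \ref{laplace} with a larger $R$. Summing the errors in lemma \ref{criterion} shows that for $L\ge1$
\be\label{transfer}
\text{the laws under $\tilde\nu_L$ and $\tilde\nu_{2\ell}$ in a cube of side $\ell$ differ by at most }C/R+o(1).
\ee
We will apply these bounds to linear observables, whose fourth moments are controlled by lemma \ref{gauss}. Truncation then gives the same bounds for covariances, with a square root on the error and a factor of the squared $L^4$ norm.

\subsubsection{conserved fields}

Let $g\ge0$ be a smooth even bump at scale $1/m$, supported in $|x|\le1/m$, with $\int g=1$. Then $\hat g(p)\ge\frac12$ for $|p|\le m$. Let $X$ be a centered, stationary, divergence free vector field on the cubic torus, with covariance symbol $\hat X(p)$. Let $\Pi_i(x)$ be the covariance of $g*X_i$ at the points $0$ and $x$. We claim that
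\be\label{conserved}
\hat X(p)\le C|p|^2\sum_i\int|x|^2|\Pi_i(x)|\,dx\qquad\text{for }0<|p|\le m .
\ee
Indeed $\Pi_i$ is even, so $|\hat\Pi_i(p)-\hat\Pi_i(0)|\le\frac12|p|^2\int|x|^2|\Pi_i|$. Since $X$ is divergence free, $\hat\Pi_i$ vanishes at the momentum of length $2\pi/L$ along the $i$th axis. Every $p\ne0$ is at least this long, so $\hat\Pi_i(p)\le|p|^2\int|x|^2|\Pi_i|$. Finally the positive matrix $\hat X$ is bounded by its trace $\hat g^{-2}\sum_i\hat\Pi_i$.

\subsubsection{the Coulomb phase}

Consider case (P) without gauge fixing. Let $X=e\ep^{-2}J$, so that $\langle X,f\rangle=eJ(f)$. Let $g_x$ be the translate of $g$ by $x$, regarded as a vector field in the direction $i$, and put $Y_x=\langle A,D_m^{-1}g_x\rangle$. This is a local observable. By lemma \ref{gauss} its $L^4$ norm is $O(m^{5/2})$, and
\be\label{pi}
\Pi_i(x)=\langle g_0,D_m^{-1}g_x\rangle-\tilde\nu(Y_0Y_x).
\ee
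The first term vanishes for $|x|>3/m$. So (\ref{cluster}) gives $|\Pi_i(x)|\le Cm^5e^{-cm|x|}$.

Next we show that $\Pi_i(0)=o(m^5)$ on the torus of side $2\ell$. Write (\ref{pi}) as a sum over modes. The longitudinal modes are free and contribute nothing. By lemma \ref{laplace} every transverse mode with $\om\le T^2$ has at least $1-o(1)$ times its free variance. This includes $p=0$, since reduction to the cell decreases each $|a_i|$. The modes with $\om>T^2$ contribute $o(m^5)$, since $g$ is smooth and $T/m\to\infty$.

By (\ref{transfer}) we now have $|\Pi_i(x)|\le\Pi_i(0)\le(CR^{-1/2}+o(1))m^5$ for all $L\ge1$. Together with the exponential bound, this makes $\int|x|^2|\Pi_i|$ as small as we like if $R$ and then $m$ are large. So (\ref{conserved}) gives $\hat X(p)\le\delta\,\om(p)$ for $0<|p|\le m$.

The counter term $\mu_\ep$ does not depend on $\ka$, so up to normalization neither do the weights $W(J)$. By lemma \ref{mono} the bound $\hat X\le\delta\om$ therefore holds also for $\ka=0$. In that case lemma \ref{gauss} reads $\hat D=\om^{-1}-\om^{-2}\hat X$. This proves part 1.

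\subsubsection{the Higgs phase}

In case (H) let $X$ be the vector field dual to $F$. It is divergence free since $dF=0$. Lemma \ref{gauss} and (\ref{cluster}) give $|\Pi_i(x)|\le Cm^3e^{-cm|x|}$. So (\ref{conserved}) yields $\hat D(p)\le C/m^2$ for $|p|\le m$. For larger $p$ use $\hat D\le1/\om$. This proves part 2.

For part 3 let $f$ be smooth with compact support. For large $L'$ and $L\ge L'$, the expectation $\nu(e^{iF(f)})$ is within $Ce^{-cmL'}$ of its value on the cubic torus of side $\ep\lceil L'/\ep\rceil$. By theorem \ref{main} the latter converges as $\ep\to0$. Since $L'$ is arbitrary, the joint limit exists. Lemma \ref{gauss} gives the exponential bound, the convergence of moments, and continuity in $f\in L^2$. Translation invariance, the cubic symmetries, and (\ref{cluster}) pass to the limit. So does reflection positivity, which holds for $\tilde\nu$ on dyadic tori.

By lemma \ref{laplace}, $\Pi_i(0)\ge cm^3$ on the torus of side $2\ell$, with $c$ independent of $R$. By (\ref{transfer}) with $R$ large, a bound of the same form holds in the limit. So the limit is not zero.

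Finally, tilted tori have the same infinite volume limit as cubic ones, by the third fact above. By part 3 of theorem \ref{main} this limit is therefore invariant under the rotation through $\arctan\frac12$ about the third axis. The angle is an irrational multiple of $\pi$, because $(2+i)/(2-i)=(3+4i)/5$ is not a root of unity. By continuity in $f$ we have invariance under all rotations about this axis. With the cubic symmetries these generate $O(3)$. \qed

\bigskip
\noindent\textbf{Remarks}. Several questions are not settled here. Outside the Higgs regime we have only subsequential infinite volume limits, and we have not shown that they are unique or rotation invariant. We have not shown that the limits are non-Gaussian. Theorem \ref{phases} shows that the long distance behavior changes as $\mu$ crosses a bounded interval, but it does not give the location or the order of the transition.

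\end{document}
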